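# Thick points of the log-correlated Gaussian field percolate in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thick points of the log-correlated Gaussian field are known to be totally disconnected in the plane, and to percolate in sufficiently high dimension. We prove that they percolate in every dimension $d\ge3$. More precisely, there is a constant $\alpha_c(d)$ such that the set of points of thickness exactly $\alpha$ is path connected if $|\alpha|\le\alpha_c(d)$ and totally disconnected otherwise. We show that $\alpha_c(d)>0$ if and only if $d\ge3$, and that $\alpha_c(d)\sim\sqrt{2d}$ as $d\to\infty$. As a consequence, in every dimension $d\geq 3$, the distance exponent of the associated exponential metric vanishes for large parameters. The phase transition also transfers to the polynomially correlated Gaussian free field.

## 1. Introduction

Let $\phi$ be the log-correlated Gaussian field on $\mathbb R^d$, $d\ge2$. It has covariance $-\log|x-y|$ and is defined modulo an additive constant. For $d=2$ it is the Gaussian free field (GFF). Let $\phi_r(x)$ be its average over the sphere of radius $r$ about $x$. The set of $\alpha$-thick points is
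$$\mathcal T_\alpha=\Big\{x\in\mathbb R^d:\ \lim_{r\to0}\frac{\phi_r(x)}{\log(1/r)}=\alpha\Big\}.$$

### Previous results

The size of this set is well understood. Its Hausdorff dimension is $d-\alpha^2/2$ for $|\alpha|<\sqrt{2d}$ [K, HMP, CH]. Chen [C1, C2] obtained dimension formulas for polynomially correlated free fields, as a first step towards the geometry of free fields in higher dimensions. The best known results on connectivity are the following.

* Aru, Papon and Powell [APP] proved that for $d=2$ the set $\mathcal T_\alpha$ is totally disconnected for all $\alpha\neq0$. Their proof uses the coupling with $\mathrm{CLE}_4$.
* Ding, Gwynne and Zhuang [DGZ2] proved that for each $\alpha>0$ and all sufficiently large $d$, the larger set where the lower limit is at least $\alpha$ contains an unbounded path. The explicit dimension bound they record, for the branching random walk analogue, exceeds $2^{2000}$. They leave the statement for $\mathcal T_\alpha$ itself as an expectation.

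These results do not say what happens in dimensions such as $3$ and $4$. For $d\ge 3$ they do not describe the transition in $\alpha$.

### New results

**Theorem 1 (sharp transition).** For every $d\ge2$ there is a deterministic $\alpha_c=\alpha_c(d)\in[0,\sqrt{2(d-1)}]$ such that almost surely the following hold.

(a) For every $\alpha\in[-\alpha_c,\alpha_c]$, every connected open set $U\subset\mathbb R^d$ and all $x,y\in U$, there is a continuous path $P:[0,1]\to U$ from $x$ to $y$ with $P((0,1))\subset\mathcal T_\alpha$. In particular, $\mathcal T_\alpha$ is path connected and locally path connected, and it contains an unbounded path.

(b) The set $\{x:\liminf_{r\to0}\phi_r(x)/\log(1/r)>\alpha_c\}$ is totally disconnected, and so is the corresponding set for $-\phi$. In particular, $\mathcal T_\alpha$ is totally disconnected whenever $|\alpha|>\alpha_c$.

**Theorem 2 (critical dimension).** $\alpha_c(d)>0$ if and only if $d\ge3$.

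**Theorem 3 (high dimensions).** $\alpha_c(d)/\sqrt{2d}\to1$ as $d\to\infty$.

Theorem 1(a) includes the critical value. This is reminiscent of planar fractal percolation [CCD]. The case $d=2$ of Theorems 1 and 2 gives a new proof of the theorem of [APP], with no use of conformal loop ensembles. Theorem 3 says that in high dimension percolation persists up to nearly the largest thickness that occurs at all.

Section 8 gives two consequences. The first concerns the exponential metric with parameter $\xi$. In the plane its distance exponent $Q(\xi)$ is always positive [DGS]. In [DGZ2] the set-to-set exponent, if it exists, was shown to be negative for large $d$ and $\xi$, and it was predicted that $Q(\xi)=0$ in that regime; see also [DGZ1, Problem 7.2]. We prove both statements for every $d\ge3$ and all large $\xi$. The second consequence is a version of Theorems 1 and 2 for the polynomially correlated GFF of [C1].

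### Method

Positivity of $\alpha_c$ (Section 4) comes from discarding, at a sparse sequence of scales, the lowest white-noise coefficient in each block. The remaining coefficients strictly dominate independent centred Gaussians. For $d\ge3$ a two-dimensional surface can avoid all the discarded regions, and planar duality on this surface gives a crossing at a level proportional to the number of scales. For a single smooth field, positivity of the critical level in $d\ge3$ was proved in [DRRV] by a different method.

Section 3 upgrades a crossing that is thick at one scale to a crossing that is thick at all coarser scales. Crossings need not intersect when $d\ge3$, so in Section 5 we join them in the space of positions and scales, using Gaussian isoperimetry. Section 6 iterates this construction, with a feedback rule that produces exact thickness. Section 7 adapts Subag's Hessian algorithm for spin glasses [S] to prove Theorem 3.

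## 2. Preliminaries

Balls $B(x,r)$ are closed. A *continuum* is a nonempty compact connected set. We use the boundary bumping lemma: if a continuum $\Gamma$ contains a point $x$ of a ball $B$ and a point outside $B$, then the component of $x$ in $\Gamma\cap B$ meets $\partial B$. For Gaussian concentration, Gaussian isoperimetry and Dudley's entropy bound, see [LT].

Fix a smooth radial $\kappa\ge0$ supported in $B(0,1/2)$ with $\int\kappa^2=1$. Unless stated otherwise, constants $c,C>0$ depend only on $d$ and $\kappa$. Let $W$ be white noise on $\mathbb R^d\times\mathbb R$. For integers $0\le m\le n$ put
$$h_{m,n}(x)=\int_m^n\!\!\int_{\mathbb R^d} e^{td/2}\,\kappa(e^t(x-y))\,W(dy,dt),\qquad h_n=h_{0,n}.$$
These are smooth centred Gaussian fields with the following properties.

* The variance of $h_{m,n}(x)$ is $n-m$.
* Their joint law is invariant under isometries of $\mathbb R^d$.
* The family $(h_{k+m,k+n}(e^{-k}\,\cdot))_{m,n}$ has the same law as $(h_{m,n})_{m,n}$.
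* The value $h_{m,n}(x)$ depends only on the noise within spatial distance $e^{-m}/2$ of $x$.

We realise $\phi$, modulo constants, as the same integral over all $t\in\mathbb R$ [DRSV].

**Lemma 2.1.** Let $0\le m<n\le u$ and let $B$ be a unit ball. With probability at least $1-e^{-u}$,
$$\sup_B|h_{m,n}|\le C\sqrt{u(n-m)},\qquad \sup_B|\nabla h_n|\le Ce^n\sqrt u .$$

*Proof.* For each multi-index $\gamma\ne0$, the variance of $e^{-n|\gamma|}\partial^\gamma h_{m,n}(x)$ is bounded uniformly in $m,n$. By the Sobolev inequality, the supremum of $e^{-n}|\nabla h_{m,n}|$ over a ball of radius $e^{-n}$ has mean at most $C$. Hence the supremum of $|h_{m,n}|$ over that ball has mean at most $C\sqrt{n-m}$. Apply Gaussian concentration and a union bound over $Ce^{dn}$ such balls. ∎

By Borel–Cantelli, almost surely, for every bounded set $\mathcal D$ and all large $n$,
$$|h_m(w)-h_n(z)|\le C\sqrt{m(m-n)}+C\sqrt n\,e^n|w-z|\qquad(m\ge n,\ z,w\in\mathcal D).\tag{2.1}$$

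Call $\chi:[0,\infty)\to\mathbb R$ *admissible* if it is $\frac12$-Hölder, $\chi(0)=1$ and $\chi(a)=O(a^{-1/2})$. Let $\phi^\chi_t$ be the result of applying to $\phi$ the Fourier multiplier $\chi(e^{-t}\rho)-\chi(\rho)$, where $\rho$ is the modulus of the frequency.

**Lemma 2.2.** If $\chi$ is admissible, then almost surely $\sup_{|t-n|\le1}|\phi_t^\chi-h_n|=O(\sqrt n)$, uniformly on bounded sets.

*Proof.* Here constants may depend on $\chi$. In polar coordinates $\rho\omega$, the spectral measure of $\phi$ is $\rho^{-1}d\rho\,d\omega$, where $d\omega$ is the uniform probability measure on the sphere. Put $\mathsf m(\rho)=\min(\rho,1/\rho)$. The layer $s$ of the white noise carries the fraction $\mathsf k(e^{-s}\rho)\,ds$ of the spectral measure, where $\mathsf k(\rho)=c\rho^d|\hat\kappa(\rho)|^2\le C\mathsf m(\rho)$.

Thus $X(\cdot,t)=\phi^\chi_t-h_n$ is stationary. Its spectral density relative to that of $\phi$ is
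$$\int_{\mathbb R}\big|\chi(e^{-t}\rho)-\chi(\rho)-1_{[0,n]}(s)\big|^2\,\mathsf k(e^{-s}\rho)\,ds\le C\mathsf m(\rho)+C\mathsf m(e^{-n}\rho).$$
For the inequality, compare both the multiplier and the indicator with $1_{[1,e^n]}(\rho)$. So $X$ has bounded variance. Together with the Hölder and decay bounds on $\chi$, this also gives
$$\mathbb E|X(x,t)-X(x',t')|^2\le C(e^n|x-x'|+|t-t'|)^{1/2}.$$
By Dudley's bound, the supremum of $|X|$ over $B(x,e^{-n})\times[n-1,n+1]$ has bounded mean. Concentration, a union bound and Borel–Cantelli finish the proof. ∎

The Fourier transform $\chi_0$ of the uniform probability measure on the unit sphere is admissible, and $\phi_t^{\chi_0}=\phi_{e^{-t}}-\phi_1$. From now on we therefore replace $\phi_r(x)/\log(1/r)$ by $h_n(x)/n$ in all definitions of thickness.

## 3. The critical level

Define the crossing level
$$\ell_{m,n}(x)=\max_\Gamma\,\min_\Gamma h_{m,n},$$
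where $\Gamma$ ranges over continua in $B(x,2e^{-m})$ that meet both $B(x,e^{-m})$ and $\partial B(x,2e^{-m})$. The maximum exists by compactness in the Hausdorff metric. Write $\ell_n=\ell_{0,n}(0)$, so that $\ell_{m,n}(x)$ has the law of $\ell_{n-m}$.

For a small $p=p(d)>0$, fixed in the next lemma, set
$$a_n=\sup\{a:\mathbb P(\ell_n\ge a)\ge p\},\qquad \alpha_c=\limsup_{n\to\infty}a_n/n .$$
Then $\mathbb P(\ell_n>a_n)\le p\le\mathbb P(\ell_n\ge a_n)$, and $|a_n|\le Cn$ by Lemma 2.1.

We have $\ell_n\le\max_{\partial B(0,2)}h_n$. This sphere has an $e^{-n}$-net of at most $Ce^{(d-1)n}$ points. A union bound and the gradient estimate therefore give $\alpha_c\le\sqrt{2(d-1)}$.

**Lemma 3.1.** If $p$ is small enough, the following holds for all $0\le k\le j\le n$ and every unit ball $B$. Outside an event of probability at most $Ce^{dj}\exp(-ce^{j-k})$, every continuum of diameter at least $e^{-k}$ that meets $B$ contains a point $y$ with $h_{j,n}(y)\le a_{n-j}$.

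*Proof.* We may assume $e^{j-k}>4$. Tile space by closed cubes of diameter $e^{-j}$. Call a cube *high* if its centre $x$ satisfies $\ell_{j,n}(x)>a_{n-j}$. This has probability at most $p$, and cubes whose centres are pairwise more than $5e^{-j}$ apart are independent.

By boundary bumping, a continuum violating the conclusion meets only high cubes. It therefore yields a self-avoiding sequence of $N=\lfloor e^{j-k}/2\rfloor$ successively touching high cubes, the first of which meets $B$. There are at most $Ce^{dj}3^{dN}$ candidate sequences, and each consists of high cubes with probability at most $p^{cN}$. Take $p$ small. ∎

**Corollary 3.2.** Almost surely, for every ball $B$ and every $\varepsilon>0$,
$$\limsup_{n\to\infty}\frac1n\sup\Big\{\min_\Gamma h_n:\ \Gamma\subset B\text{ a continuum},\ \operatorname{diam}\Gamma\ge\varepsilon\Big\}\le\alpha_c .$$

*Proof.* Apply Lemma 3.1 with $k$ fixed and $j=\lceil\sqrt n\,\rceil$. By Borel–Cantelli and Lemma 2.1, for large $n$ each such $\Gamma$ contains a point where $h_n\le Cj+a_{n-j}$. ∎

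**Proof of Theorem 1(b).** The set $\{\liminf h_n/n>\alpha_c\}$ is the union of the compact sets
$$F_i=\{x\in B(0,i):h_n(x)\ge(\alpha_c+1/i)n\text{ for all }n\ge i\},\qquad i\geq 1.$$
By Corollary 3.2, each $F_i$ is totally disconnected, and hence zero-dimensional. By the countable sum theorem [HW, Chapter II], their union is zero-dimensional, and hence totally disconnected. The statement for $-\phi$ follows by symmetry. ∎

**Lemma 3.3 (thickness at all scales).** There is $k_0$ such that for every $N\ge k_0$, with probability at least $p/2$, there is a continuum $\Gamma\subset B(0,2)$ of diameter at least $1$ on which
$$h_k\ge\alpha_ck-k^{2/3}\qquad\text{for all }k_0\le k\le N.$$

*Proof.* Put $\beta=\alpha_c-1/N$. The sequence $a_n-\beta n$ is unbounded above, so it has arbitrarily large record times. Choose a record time $n\ge3N$. Then
$$a_n-a_{n-j}\ge\beta j\qquad(0\le j\le n).$$
With probability at least $p$, there is a continuum $\Gamma\subset B(0,2)$ of diameter at least $1$ on which $h_n\ge a_n$.

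For $k_0\le k\le N$ put $j=k+\lceil2\log k\rceil$. By Lemmas 2.1 and 3.1, outside an event of probability $Ce^{-k}$, the following hold in $B(0,2)$:

* $|h_{k,j}|\le C\sqrt{k\log k}$ and $|\nabla h_k|\le Ce^k\sqrt k$;
* every continuum of diameter at least $e^{-k}$ contains a point where $h_{j,n}\le a_{n-j}$.

For large $k_0$, the exceptional probabilities sum to at most $p/2$. Suppose that none of the exceptional events occurs, and let $x\in\Gamma$. Boundary bumping gives a point $y\in\Gamma\cap B(x,e^{-k})$ with $h_{j,n}(y)\le a_{n-j}$. Then $h_j(y)\ge a_n-a_{n-j}\ge\beta j$. Hence
$$h_k(x)\ge\beta j-C\sqrt{k\log k}\ge\alpha_ck-k^{2/3},$$
provided $k_0$ is large. ∎

## 4. Positivity of the critical level for d ≥ 3

Let $F$ be a continuous function on a square. By planar duality, either $\{F\ge0\}$ contains a continuum joining the left and right sides, or $\{F\le0\}$ contains one joining the top and bottom. Hence:

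> **(D)** If $F$ is random and has the same law as $-F$, then with probability at least $1/2$ the set $\{F\ge0\}$ contains a continuum joining two opposite sides.

Applying (D) to $h_n$ on a flat square, and using Corollary 3.2, gives $\alpha_c\ge0$ for all $d\ge2$.

**Proposition 4.1.** If $d\ge3$, then $\alpha_c>0$.

*Proof.* Put $\rho_0=1+\sqrt d$. Fix an integer $L>2^{d+2}\rho_0$ and an integer $R\geq 1$ with
$$2^{d+1}\rho_0\sum_{i\ge1}e^{-iR}\le\tfrac12.\tag{4.1}$$
Let $m$ be large, and put $n=(m+1)R$ and $r_k=e^{-kR}$.

**Step 1: discard the minimum in each block.** For $1\le k\le m$, tile space by a grid of cubes of side $r_k$, called *cells of level $k$*. Group them into a grid of cubic *blocks* of $L^d$ cells each. For a cell $I$ of level $k$ let
$$X_I=|I|^{-1/2}\,W(I\times[kR,kR+1]),\qquad\psi_I(x)=\mathbb E[X_Ih_n(x)].$$
The $X_I$ are independent standard Gaussians. We have
$$h_n=\tilde h+\sum_IX_I\psi_I,$$
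where $\tilde h$ is a continuous centred Gaussian field independent of all the $X_I$.

Each $\psi_I$ is nonnegative and vanishes at distance $r_k/2$ or more from $I$. For each level $k$ and each $x$,
$$\sum_{I\text{ of level }k}\psi_I(x)=c_0,\qquad\text{where }c_0=\Big(\int\kappa\Big)\int_0^1e^{-td/2}\,dt>0.\tag{4.2}$$

In each block, call the cell $I^*$ with the smallest coefficient the *hole*. Let $\bar\Phi$ be the standard Gaussian tail function. For every other cell $I$ of the block, define $Y_I$ by
$$\bar\Phi(Y_I)=\bar\Phi(X_I)/\bar\Phi(X_{I^*}).$$
Then $Y_I<X_I$. Given the position and value of the minimum, the other coefficients in the block are independent standard Gaussians conditioned to exceed that value. So, given the positions of all holes, the $Y_I$ are independent standard Gaussians. Consequently
$$h^0=\tilde h+\sum_{I\text{ not a hole}}Y_I\psi_I$$
has the same law as $-h^0$, conditionally on the positions of the holes.

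Call a point *clear* if, for each $k\le m$, it is at distance at least $r_k/2$ from every hole of level $k$. At a clear point,
$$h_n-h^0=\sum_{I\text{ not a hole}}(X_I-Y_I)\psi_I,\tag{4.3}$$
and every term is nonnegative.

**Step 2: the gain is linear in $m$ at every clear point.** Call a cell *poor* if it is not a hole and $X_I-Y_I<\varepsilon$. The probability $q(\varepsilon)$ of this is the same for all cells, and tends to $0$ with $\varepsilon$.

Fix a point $z$. The events that some poor cell of level $k$ lies within $r_k$ of $z$ are independent in $k$, and each has probability at most $Cq(\varepsilon)$. Now let $z$ range over an $(r_m/2)$-net of $B(0,4)$ with at most $Ce^{dRm}$ points. The probability that at least $m/2$ of the events occur for some net point is at most
$$Ce^{dRm}\,2^m\,(Cq(\varepsilon))^{m/2}.$$
Fix $\varepsilon>0$ so small that this tends to $0$ as $m\to\infty$. By (4.2) and (4.3), with probability $1-o(1)$,
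$$h_n\ge h^0+c_0\varepsilon m/2\quad\text{at every clear point of }B(0,4).\tag{4.4}$$

**Step 3: a surface of clear points.** Let $S_0$ be the inclusion of the square $[0,2]^2\times\{0\}$ in $\mathbb R^d$. We construct a continuous map $S_m$ on the square, depending only on the positions of the holes, such that $\|S_m-S_0\|_\infty\le1/2$ and every point in its image is clear.

Fix a level $k$. Around each centre of a level-$k$ hole lying in $B(0,5)$, draw the ball of radius $\rho_0r_k$. As long as two balls intersect, replace them by a ball that contains both and whose radius is the sum of their radii.

No ball ever accounts for more than $2^d$ holes. Indeed, merging two balls with this property gives a ball of diameter at most $2^{d+2}\rho_0r_k<Lr_k$. Such a ball meets at most $2^d$ blocks, so it contains at most $2^d$ hole centres. The procedure therefore ends with finitely many disjoint balls, each of diameter at most $2^{d+1}\rho_0r_k$.

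Suppose that $S_{k-1}$ has been defined and is Lipschitz. Since $d\ge3$, its image is a compact set of zero volume. In each of the disjoint balls, choose an interior point outside this image, and project radially from that point onto the boundary of the ball. Extend by the identity outside the balls. Let $S_k$ be $S_{k-1}$ followed by this map.

Then $S_k$ is Lipschitz and $\|S_k-S_{k-1}\|_\infty\le2^{d+1}\rho_0r_k$. By (4.1) all these maps are within $1/2$ of $S_0$, so their images lie in $B(0,7/2)$. The image of $S_k$ is thus at distance at least $r_k$ from every hole of level $k$. By (4.1) again, the later steps move it by at most $r_k/2$ in total. So $S_m$ has the required properties. It need not be injective.

**Step 4: duality.** Condition on the positions of the holes, and apply (D) to $h^0\circ S_m$. The image under $S_m$ of a continuum joining opposite sides is a continuum in $B(0,4)$ of diameter at least $1$. By (4.4), with probability at least $1/2-o(1)$ there is such a continuum on which $h_n\ge c_0\varepsilon m/2$. Corollary 3.2 now gives $\alpha_c\ge c_0\varepsilon/(2R)>0$. ∎

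## 5. Joining prescribed points

In Sections 5 and 6 we allow any $d\ge2$.

A *vertex* is a pair $(z,n)\in\mathbb R^d\times\mathbb N$, with *position* $z$ and *depth* $n$. Two vertices $(z,n)$ and $(z',n')$ are *adjacent* if
$$|n-n'|\le1\quad\text{and}\quad|z-z'|\le e^{-\min(n,n')}.$$
A *chain* is a finite sequence of successively adjacent vertices, with repetitions allowed. Its consecutive pairs are its *edges*. Any two points of a continuum can be joined, at any fixed depth, by a chain whose positions lie in that continuum.

For an integer $T$, put
$$\mu_T=\mathbb E\max_{B(0,1/10)}h_T,\qquad K=\lceil T^{5/4}\rceil.$$
Lemma 2.1 gives $|\mu_{T+1}-\mu_T|\le C\sqrt T$.

**Lemma 5.1.** For large $T$ there is an event $G_T$, determined by the restrictions of $h_T,\dots,h_K$ to $B(0,6)$, with $\mathbb P(G_T)\ge1-\exp(-T^{1/4})$, on which the following hold.

(i) $\max_{B(0,1/10)}h_T\ge\mu_T-T^{2/3}$.

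(ii) Let $x,y\in B(0,1/2)$ satisfy $h_T(x),h_T(y)\ge\mu_T-T^{7/8}$. Then $(x,T)$ and $(y,T)$ are joined by a chain all of whose vertices $(z,m)$ satisfy
$$|z|\le6,\qquad T\le m\le K,\qquad h_m(z)\ge(\alpha_c-CT^{-1/8})\,m.$$

*Proof.* Regard $H=(h_m)_{T\le m\le K}$ as a Gaussian vector of continuous functions on $B(0,6)$. For $x,y\in B(0,1/2)$, let $\mathcal A_{x,y}$ be the set of vectors $(g_m)$ with the following property. There is a continuum $\Gamma\subset B(x,5)$ of diameter at least $1$, passing within $e^{-T}$ of both $x$ and $y$, on which
$$g_T\le\mu_T+T^{2/3},\qquad g_m\ge\alpha_cm-m^{2/3}\quad(T\le m\le K).\tag{5.1}$$
This set is closed in the uniform topology.

**Step 1: $\mathbb P(H\in\mathcal A_{x,y})\ge e^{-CT}$.** By concentration, the maximum of $h_T$ over a given ball of radius $1/10$ is within $T^{2/3}$ of $\mu_T$, except with probability $2\exp(-T^{1/3}/2)$. Combine this with Lemma 3.3. With probability at least $p/4$, the vector $H$ satisfies (5.1) on some continuum in $B(0,2)$ of diameter at least $1$.

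Such a continuum contains two points at distance exactly $|x-y|$. The set of all pairs in $B(0,2)^2$ at this distance has an $e^{-T}$-net consisting of at most $Ce^{2dT}$ of its own elements. Each of these pairs is an isometric image of $(x,y)$. Hence $p/4\le Ce^{2dT}\,\mathbb P(H\in\mathcal A_{x,y})$.

**Step 2: a shift of small norm.** The Cameron–Martin shifts of $H$ are the vectors
$$f_m(z)=\int_0^m\!\!\int e^{td/2}\kappa(e^t(z-w))f(w,t)\,dw\,dt,\qquad f\in L^2(\mathbb R^d\times\mathbb R).$$
Let $\mathcal K$ be the Cameron–Martin unit ball and $\Phi=1-\bar\Phi$. The Gaussian isoperimetric inequality states that
$$\mathbb P(H\in\mathcal A+r\mathcal K)\ge\Phi\big(\Phi^{-1}(\mathbb P(H\in\mathcal A))+r\big).$$
By Step 1, for a suitable $C_1$ we have $H\in\mathcal A_{x,y}+C_1\sqrt T\,\mathcal K$ with probability at least $1-e^{-(2d+1)T}$.

Fix an $e^{-T}$-net of $B(0,1/2)$ with at most $Ce^{dT}$ points. Let $G_T$ be the event that this inclusion holds for all pairs of net points, that (i) holds, and that $|\nabla h_T|\le Ce^T\sqrt T$ on $B(0,1)$. It has the required probability.

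Work on $G_T$, and let $x,y$ be as in (ii). There are a function $f$ with $\|f\|_2^2\le CT$ and a continuum $\Gamma\subset B(0,6)$ of diameter at least $1$, passing within $2e^{-T}$ of $x$ and $y$, on which $g_m=h_m+f_m$ satisfies (5.1). By Cauchy–Schwarz, $|f_K|\le C\sqrt{TK}$. Therefore
$$h_K\ge(\alpha_c-CT^{-1/8})K\quad\text{on }\Gamma.\tag{5.2}$$

**Step 3: descend where the shift is small.** Let $M=\lceil T^{1/4}\rceil$. For $1\le i\le M$, choose a point of $\Gamma$ at distance $(2+i)e^{-T}$ from $x$. The open balls of radius $e^{-T}/2$ about these points are disjoint. So one of the points, say $x'$, satisfies
$$\int_{B(x',e^{-T}/2)\times\mathbb R}f^2\le CT/M\le CT^{3/4}.$$
By the support property of $\kappa$, this gives $|f_m(x')-f_T(x')|\le CT^{3/8}\sqrt m$ for all $m\ge T$.

The oscillation of $h_T$ on the segment $[x,x']$ is at most $CM\sqrt T\le CT^{3/4}$. Thus, for $T\le m\le K$,
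$$\begin{aligned}h_m(x')&=h_T(x')+(g_m-g_T)(x')-(f_m-f_T)(x')\\&\ge(\mu_T-CT^{7/8})+(\alpha_cm-m^{2/3}-\mu_T-T^{2/3})-CT^{3/8}\sqrt m\\&\ge(\alpha_c-CT^{-1/8})m.\end{aligned}$$
The case $m=T$ and the oscillation bound give the same estimate for $h_T$ on all of $[x,x']$.

Choose $y'$ in the same way. The chain goes from $x$ to $x'$ at depth $T$, descends to depth $K$, follows $\Gamma$ to $y'$, returns to depth $T$, and goes to $y$. The estimates above and (5.2) cover all its vertices. ∎

## 6. Paths of exact thickness

For a depth $n$, set
$$b(n)=n+\lceil2\log n\rceil,\qquad T(n)=\lceil n^{2/3}\rceil,\qquad\tau(n)=b(n)+T(n).$$
The next proposition replaces any edge by a deeper chain along which the field rises, or falls, at a rate of at least nearly $\alpha_c$.

**Proposition 6.1.** Almost surely, for every bounded set $\mathcal D$ there is $n_*$ with the following property. For each sign $\sigma\in\{\pm1\}$, one can assign to every vertex $v=(z,n)$ with $z\in\mathcal D$ and $n\ge n_*$ a vertex
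$$J_\sigma(v)\in B(z,2e^{-n})\times\{\tau(n)\}.$$
The assignment can be made so that, whenever two such vertices $v=(z,n)$ and $v'$ are adjacent, $J_\sigma(v)$ and $J_\sigma(v')$ are joined by a chain all of whose vertices $(w,m)$ satisfy
$$|w-z|\le Ce^{-n},\qquad n+1\le m\le n+2n^{5/6},\tag{6.1}$$
$$\sigma\big(h_m(w)-h_n(z)\big)\ge(\alpha_c-Cn^{-1/12})(m-n).\tag{6.2}$$

*Proof.* By symmetry we take $\sigma=1$. Write $b,T,\tau$ for $b(n),T(n),\tau(n)$.

Tile space by closed cubes of diameter $e^{-b}/10$, called *$n$-cubes*. An $n$-cube with centre $u$ is *good* if $G_T$ occurs for the fields $(h_{b,b+m}(u+e^{-b}\,\cdot))_{m}$, and *bad* otherwise. Its *peak* is a chosen maximiser of $h_{b,\tau}$ on $B(u,e^{-b}/10)$. Cubes whose centres are pairwise more than $13e^{-b}$ apart are independent.

**Step 1: bad cubes are few.** A ball of radius $11e^{-n}$ meets at most $Cn^{2d}$ of the $n$-cubes. Any $n$ cubes include at least $cn$ independent ones. So the probability that the ball meets $n$ bad cubes is at most
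$$\big(Cn^{2d}\exp(-n^{1/6})\big)^{cn}.$$
Take a union bound over $O(e^{dn})$ such balls and apply Borel–Cantelli. Almost surely, for all large $n$, every ball of radius $10e^{-n}$ centred in $\mathcal D$ meets fewer than $n$ bad $n$-cubes.

**Step 2: definition of $J_1$.** Given $v=(z,n)$, consider the bad $n$-cubes and bad $(n-1)$-cubes that meet $B(z,10e^{-n})$. There are at most $2n$ of them, each of diameter at most $Cn^{-2}e^{-n}$. Their projections on a coordinate axis have total length at most $Ce^{-n}/n$.

We can therefore choose $x(v)\in B(z,e^{-n})$ so that the two hyperplanes $\{w:w_1=x_1(v)\}$ and $\{w:w_2=x_2(v)\}$ miss all these cubes. Choose an $n$-cube containing $x(v)$; it is good. Let $\pi(v)$ be its peak, and set $J_1(v)=(\pi(v),\tau)$.

**Step 3: the connecting chain.** Let $v'=(z',n')$ be adjacent to $v$, and first suppose $n'\in\{n,n+1\}$. Join $x(v)$ to $x(v')$ by two segments through the point
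$$(x_1(v),x_2(v'),\dots,x_d(v')).$$
This route lies in $B(z,10e^{-n})\cap B(z',10e^{-n'})$. Its first segment lies in $\{w_1=x_1(v)\}$, and its second in $\{w_2=x_2(v')\}$. So it meets only good $n$-cubes.

We obtain a sequence of successively touching good $n$-cubes, from the cube chosen for $v$ to a cube containing $x(v')$. The peaks of two touching cubes lie within $e^{-b}/5$ of either centre. By Lemma 5.1 they are joined by a chain that begins and ends at depth $\tau$.

The point $\pi(v')$ also lies within $e^{-b}/5$ of the centre of the last cube. Moreover, $0\le b(n')-b\le2$ and $0\le T(n')-T\le1$. By (2.1) and Lemma 5.1(i),
$$h_{b,\tau}(\pi(v'))\ge\mu_{T(n')}-T(n')^{2/3}-C\sqrt n\ge\mu_T-T^{7/8},$$
where we used $\sqrt n\le T^{3/4}$. So Lemma 5.1(ii) joins the last peak to $(\pi(v'),\tau)$. At most three further steps at the same position reach $J_1(v')$.

Every vertex $(w,m)$ of the resulting chain satisfies (6.1), has $m-n\ge n^{2/3}$, and obeys
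$$h_{b,m}(w)\ge(\alpha_c-Cn^{-1/12})(m-b)-C\sqrt n.$$
By (2.1), $|h_b(w)-h_n(z)|\le C\sqrt{n\log n}$. Since $\sqrt{n\log n}=o(n^{7/12})$, inequality (6.2) follows.

If $n'=n-1$, use the chain constructed for $(v',v)$ in reverse. Since $|h_n(z)-h_{n'}(z')|\le C\sqrt n$, the same bounds hold with a larger $C$. ∎

### Proof of Theorem 1(a)

Fix a realisation for which (2.1) and Proposition 6.1 hold. The rest of the argument is deterministic, so it applies to all $\alpha,U,x,y$ at once.

Let $\Pi$ be a polygonal path from $x$ to $y$ in $U$, and let $\mathcal D$ be its $1$-neighbourhood. Take $n_0$ large. Let $\mathcal C_0$ be a chain along $\Pi$ at depth $n_0$, from $(x,n_0)$ to $(y,n_0)$. Define the *error* of a vertex by
$$\mathcal E(z,n)=h_n(z)-\alpha n.$$

**Construction.** Given $\mathcal C_g$, give a vertex $v$ the sign $\sigma(v)=1$ if $\mathcal E(v)<0$, and $\sigma(v)=-1$ otherwise. Its successor is $v^*=J_{\sigma(v)}(v)$. The first and last vertices of the chain are exceptions: for them we put $(z,n)^*=(z,\tau(n))$. Call the first and last edges *end edges*.

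Form $\mathcal C_{g+1}$ by replacing each edge $(v,v')$ with a chain of at least two edges from $v^*$ to $v'^*$, as follows.

* If the edge is not an end edge and $\sigma(v)=\sigma(v')$, use the chain of Proposition 6.1.
* Otherwise, follow a straight segment at the depth of $v^*$, and then adjust the depth by at most three steps.

In both cases (6.1) holds. Hence all depths in $\mathcal C_g$ are at least $n_0+g$, and all positions stay within $Ce^{-n_0}$ of $\Pi$.

Assign consecutive subintervals of $[0,1]$ to the edges of $\mathcal C_0$. When an edge is replaced, divide its interval equally among the new edges. Let $P_g$ be the resulting piecewise linear path through the positions of $\mathcal C_g$. Then $\|P_{g+1}-P_g\|_\infty\le Ce^{-n_0-g}$. So $P_g$ converges uniformly to a continuous path $P$ from $x$ to $y$, which lies in $U$ if $n_0$ is large.

**Control of the error.** Fix $t\in(0,1)$. Choose a nested sequence of edges, one in each generation, whose intervals contain $t$. Let $v_g=(z_g,n_g)$ be the first vertex of the edge in generation $g$. By (6.1), $|P(t)-z_g|\le Ce^{-n_g}$. By (2.1) and (6.1),
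$$|\mathcal E(v_{g+1})-\mathcal E(v_g)|\le Cn_g^{11/12},\qquad|\mathcal E(P(t),n)-\mathcal E(v_g)|\le Cn_g^{11/12}\quad(n_g\le n\le n_{g+1}).\tag{6.3}$$

Suppose the edge in generation $g$ is not an end edge. We claim that
$$|\mathcal E(v_{g+1})|\le\max\Big\{|\mathcal E(v_g)|+Cn_g^{-1/12}(n_{g+1}-n_g),\ Cn_g^{11/12}\Big\}.\tag{6.4}$$

* If the two signs differ, the error changes sign along the edge. Then $|\mathcal E(v_g)|\le C\sqrt{n_g}$ by (2.1), and (6.3) gives the claim.
* If both signs are $+1$, then $\mathcal E(v_g)<0$, so $\mathcal E(v_{g+1})\le Cn_g^{11/12}$ by (6.3). Since $\alpha\le\alpha_c$, inequality (6.2) gives $\mathcal E(v_{g+1})\ge\mathcal E(v_g)-Cn_g^{-1/12}(n_{g+1}-n_g)$.
* If both signs are $-1$, the argument is symmetric and uses $\alpha\ge-\alpha_c$.

This proves (6.4). Since $n_{g+1}\le2n_g$, we have
$$n_g^{-1/12}(n_{g+1}-n_g)\le C\big(n_{g+1}^{11/12}-n_g^{11/12}\big).$$
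So for a large constant $C_2$, the quantity $(|\mathcal E(v_g)|-C_2n_g^{11/12})_+$ does not increase at such a step.

The intervals shrink to points and $0<t<1$, so only finitely many of the chosen edges are end edges. Let $j=j(t)$ be the depth $n_g$ of the last of them, or $n_0$ if there is none. Together with (6.3), we obtain
$$|h_n(P(t))-\alpha n|\le|h_j(P(t))-\alpha j|+Cn^{11/12}\qquad(n\ge j).\tag{6.5}$$
Hence $P(t)\in\mathcal T_\alpha$. For later use, note that
$$j=n_0\quad\text{or}\quad\operatorname{dist}(P(t),\{x,y\})\le Ce^{-j}.\tag{6.6}$$

The remaining assertions follow by taking the endpoints in $\mathcal T_\alpha$, which we have shown to be dense, and concatenating paths. ∎

### Proof of Theorem 2

Proposition 4.1 covers $d\ge3$. Let $d=2$. By Theorem 1(a), there is a path from $(-2,0)$ to $(2,0)$ in $(-3,3)\times(-1,1)$ whose interior points lie in $\mathcal T_{\alpha_c}$. There is also a path from $(0,-2)$ to $(0,2)$ in $(-1,1)\times(-3,3)$ whose interior points lie in $\mathcal T_0$. These paths meet at an interior point of both, so $\alpha_c(2)=0$. ∎

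## 7. High dimensions: proof of Theorem 3

We already know that $\alpha_c\le\sqrt{2(d-1)}$, so it remains to prove the lower bound. In this section $d$ is large and constants $C$ are absolute.

Let $u(\cdot,s)$ be the convolution of $\phi$ with the centred Gaussian density of covariance $(s/d)\,\mathrm{Id}$. The function $u$ is smooth for $s>0$, and $\partial_su=\Delta u/(2d)$. For fixed $d$, Lemma 2.2 gives $u(\cdot,e^{-2n})=h_n+o(n)$ locally uniformly. Define the rescaled traceless Hessian
$$M(x,s)=s\Big(\nabla^2u(x,s)-\frac{\Delta u(x,s)}d\,\mathrm{Id}\Big).$$
Write $\lambda_1\ge\lambda_2\ge\cdots$ for eigenvalues. Let $\mathcal P_n$ be the compact set of sequences $\mathbf p=(x_k,s_k)_{0\le k<n}$ with
$$|x_0|\le4,\qquad|x_{k+1}-x_k|\le4e^{-k},\qquad s_k\in[e^{-2k-2},e^{-2k}],$$
and put
$$Z_n=\min_{\mathbf p\in\mathcal P_n}\sum_{k<n}\lambda_4(M(x_k,s_k)).$$

**Lemma 7.1.** Almost surely, $\limsup_n Z_n/n\le\alpha_c$.

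*Proof.* Fix $n$ and the realisation of $u$. We define a family of trajectories along which $s$ decreases from $1$ to $e^{-2n}$. Each starts at a point of the segment $[-3,3]\times\{0\}$.

In stage $k$, the parameter $s$ decreases from $e^{-2k}$ to $e^{-2k-2}$ in $N$ equal steps, of size $\delta$ say. Let $y$ be the position at the start of the stage. From $(x,s)$ we allow any move to $(x+\sqrt\delta\,v,s-\delta)$ with $v$ in the set
$$V=\big\{v:\ |v|=1,\ v\perp\nabla u(x,s),\ v\perp x-y,\ v^{\mathsf T}M(x,s)v\ge\lambda_4(M(x,s))\big\}.$$

The orthogonality conditions define a subspace of codimension at most two. On this subspace the quadratic form $M-\lambda_4\mathrm{Id}$ has at least two nonnegative eigenvalues. Shrinking the component of $v$ in the negative eigenspaces, and renormalising, deforms $V$ within itself onto a sphere of dimension at least one. So $V$ is nonempty and connected.

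All the constraints are closed, so the set of trajectories with a given number of steps is compact. Forgetting the last step maps it onto the previous such set, with connected fibres. By induction, the set of complete trajectories is a continuum. Hence so is the set $\Gamma$ of their final positions.

Since $v\perp x-y$, squared displacements add within a stage. The position therefore stays within $e^{-k}$ of $y$ during stage $k$, and the total displacement is less than $2$. It follows that $\Gamma\subset B(0,5)$ and $\operatorname{diam}\Gamma\ge2$. It also follows that any choice of one state from each stage of a trajectory belongs to $\mathcal P_n$.

By Taylor's formula and the heat equation, one move changes $u$ by
$$\frac\delta{2s}\,v^{\mathsf T}M(x,s)v+O(\delta^{3/2}),$$
with an error that is uniform over trajectories. In each stage, $\sum\delta/(2s)\to1$ as $N\to\infty$. So for large $N$,
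$$\min_\Gamma u(\cdot,e^{-2n})\ge\min_{B(0,3)}u(\cdot,1)+Z_n-1.$$
Now apply Corollary 3.2. ∎

**Lemma 7.2.** There are numbers $\varepsilon_d\to0$ such that $\mathbb P\big(Z_n\ge(1-\varepsilon_d)\sqrt{2d}\,n\big)\ge1/2$ for all $n$.

*Proof.* Let $\mathcal S$ be the space of traceless symmetric matrices with the Hilbert–Schmidt norm. For $A\in\mathcal S$,
$$\int(\omega^{\mathsf T}A\omega)^2\,d\omega=\frac{2\|A\|^2}{d(d+2)}.\tag{7.1}$$
As a linear functional of $\phi$, the variable $\langle A,M(x,s)\rangle$ has Fourier symbol
$$-d\,(\omega^{\mathsf T}A\omega)\,w(s\rho^2/d)\,e^{i\rho\omega\cdot x},\qquad w(z)=ze^{-z/2}.$$

**Step 1: one matrix.** Integrating the squared modulus of the symbol against $\rho^{-1}d\rho\,d\omega$ gives
$$\operatorname{Var}\langle A,M(x,s)\rangle=\frac d{d+2}\|A\|^2.$$
So $M(x,s)$ is distributed as $\sqrt{d/(d+2)}$ times the traceless part of a GOE matrix with off-diagonal variance $1/2$.

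Put $q=\lceil\sqrt d\,\rceil$ and $\Lambda=q^{-1}\sum_{i=4}^{q+3}\lambda_i$, so that $\lambda_{q+3}\le\Lambda\le\lambda_4$. Since $q=o(d)$, the semicircle law and Gaussian concentration of eigenvalues give
$$\mathbb E\Lambda(M(x,s))\ge(1-o(1))\sqrt{2d}.\tag{7.2}$$

**Step 2: covariance across scales.** Let $\mathbf M(\mathbf p)=(M(x_k,s_k))_{k<n}\in\mathcal S^n$, where $\mathcal S^n$ has the Euclidean product norm. Put
$$\varrho(\mathbf p,\mathbf p')=\max_k\big(e^k|x_k-x_k'|+e^{2k}|s_k-s_k'|\big).$$
We claim that for $\mathbf A\in\mathcal S^n$ with $\|\mathbf A\|\le1$,
$$\operatorname{Var}\langle\mathbf A,\mathbf M(\mathbf p)\rangle\le C,\qquad\operatorname{Var}\langle\mathbf A,\mathbf M(\mathbf p)-\mathbf M(\mathbf p')\rangle\le Cd\,\varrho(\mathbf p,\mathbf p')^2.\tag{7.3}$$

Let $z_k=e^{-2k}\rho^2/d$ and $w_k=(z_k+z_k^2)e^{-z_k/20}$. The factor $w(s_k\rho^2/d)e^{i\rho\omega\cdot x_k}$ has modulus at most $w_k$. It changes by at most $C\sqrt d\,\varrho(\mathbf p,\mathbf p')\,w_k$ when $\mathbf p$ is replaced by $\mathbf p'$. Moreover, $\sum_kw_k\le C$ and $\int w_k\,d\rho/\rho\le C$. By Cauchy–Schwarz, the first variance is at most
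$$Cd^2\sum_k\iint w_k\,(\omega^{\mathsf T}A_k\omega)^2\,\frac{d\rho}\rho\,d\omega,$$
which is at most $C$ by (7.1). The second bound follows in the same way.

**Step 3: uniformity in $\mathbf p$.** For $\eta\le1$, the set $\mathcal P_n$ has an $\eta$-net for $\varrho$ of size at most $(C/\eta)^{(d+1)n}$. To see this, approximate the points successively. Once $x_k$ is approximated, $x_{k+1}$ lies in a known ball of radius $5e^{-k}$. Let $\mathcal N$ be such a net with $\eta=d^{-2}$.

Put $F(\mathbf p)=\sum_k\Lambda(M(x_k,s_k))$. By the Hoffman–Wielandt inequality, $F$ is a $\sqrt{n/q}$-Lipschitz function of $\mathbf M(\mathbf p)$. Concentration and (7.3) give
$$\mathbb E\max_{\mathcal N}|F-\mathbb EF|\le C\sqrt{n/q}\,\sqrt{dn\log d}\le Cn\,d^{1/4}\sqrt{\log d}.\tag{7.4}$$

Next consider the Gaussian process $\langle\mathbf A,\mathbf M(\mathbf p)-\mathbf M(\mathbf p')\rangle$, indexed by $\|\mathbf A\|\le1$ and $\varrho(\mathbf p,\mathbf p')\le d^{-2}$. By (7.3), its standard deviations are at most $Cd^{-3/2}$. Its covering number at radius $\sqrt d\,\eta$ in the canonical metric is at most $(C/\eta)^{Cd^2n}$. Dudley's bound gives
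$$\mathbb E\sup_{\varrho(\mathbf p,\mathbf p')\le d^{-2}}\|\mathbf M(\mathbf p)-\mathbf M(\mathbf p')\|\le Cd^{-3/2}\sqrt{d^2n\log d}\le C\sqrt n.\tag{7.5}$$

The mean $\mathbb EF$ does not depend on $\mathbf p$. By (7.4) and (7.5),
$$\mathbb E\sup_{\mathcal P_n}|F-\mathbb EF|\le Cn\,d^{1/4}\sqrt{\log d}.$$
Since $Z_n\ge\min_{\mathcal P_n}F$, the lemma follows from (7.2) and Markov's inequality. ∎

Lemmas 7.1 and 7.2 give $\alpha_c(d)\ge(1-\varepsilon_d)\sqrt{2d}$, which proves Theorem 3. ∎

## 8. Two consequences

### The exponential metric

For $\xi>0$, let $D_n(x,y)$ be the infimum of $\int e^{\xi h_n}\,|dz|$ over piecewise smooth paths from $x$ to $y$. Following [DGZ1, DGZ2], the point-to-point exponent $Q(\xi)$ is defined by
$$\operatorname{median}D_n(x,y)=e^{-(1-\xi Q(\xi))n+o(n)}.$$
The set-to-set exponent $\widetilde Q(\xi)$, if it exists, is defined in the same way for two disjoint compact sets with nonempty interiors. The proof below is local, so it also applies to any approximation that differs from $h_n$ by $o(n)$ locally uniformly.

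**Corollary 8.1.** Let $d\ge3$.

(i) If $\xi\ge d/\alpha_c$ and $x\ne y$ are fixed, then $D_n(x,y)=e^{-n+o(n)}$ almost surely. Thus $Q(\xi)=0$.

(ii) For every $\xi>0$ and disjoint compact sets $A_1,A_2$ with nonempty interiors, almost surely
$$e^{-(1+\xi\alpha_c)n-o(n)}\le D_n(A_1,A_2)\le e^{-(1+\xi\alpha_c-d)n+o(n)}.$$
Thus $-\alpha_c\le\widetilde Q(\xi)\le-\alpha_c+d/\xi$ whenever this exponent exists. In particular it is negative for $\xi>d/\alpha_c$.

*Proof.* By (2.1), the oscillation of $h_n$ over distances $O(e^{-n})$ is $o(n)$ on bounded sets. A fixed point $x$ almost surely has $h_n(x)=o(n)$. This gives the lower bound in (i).

Apply Corollary 3.2 to $-h_n$. It shows that every path from $A_1$ to $A_2$ visits a point of a fixed bounded set at which $h_n\ge-\alpha_cn-o(n)$. This gives the lower bound in (ii).

For the upper bounds, let $P$ be the path from $x$ to $y$ constructed in Section 6 with $\alpha=-\alpha_c$. For $z=P(t)$ write $\delta(z)=\operatorname{dist}(z,\{x,y\})$. By (6.6), $\delta(z)=O(e^{-j})$ uniformly in $t$. Since $x,y\in\mathcal T_0$, estimate (2.1) gives $h_{\min(j,n)}(z)=o(n)$ uniformly in $t$. Using (6.5) when $j\le n$, we obtain
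$$h_n(z)\le-\alpha_c\log\big(1+e^n\delta(z)\big)+o(n)$$
uniformly along $P$.

Join $x$ to $y$ by a polygonal path through a self-avoiding sequence of grid cubes of side $e^{-n}$ that meet $P$. This gives
$$D_n(x,y)\le e^{-n+o(n)}\sum_{k\in\mathbb Z^d,\ |k|\le O(e^n)}(1+|k|)^{-\xi\alpha_c}.$$
The sum is $O(n)$ when $\xi\alpha_c\ge d$, which proves (i).

For (ii), take $x$ and $y$ in the interiors of $A_1$ and $A_2$. Use a subpath of $P$ that joins the two sets and stays a positive distance from $x$ and $y$. It meets $O(e^{dn})$ cubes, each of which costs at most $e^{-n-\xi\alpha_cn+o(n)}$. ∎

### The polynomially correlated free field

Let $d\ge3$, and let $\theta$ be the GFF with covariance $(I-\Delta)^{-1}$ studied in [C1]. Let $\theta_r$ denote its sphere averages, so that $r^{d/2-1}\theta_r(x)$ has variance of order one for $r\le1$. In the spirit of the steep points of [C2], consider the sets on which the normalised field has a prescribed average over scales:
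$$\mathcal L_a=\Big\{x:\ \lim_{t\to\infty}\frac1t\int_{e^{-t}}^1r^{d/2-1}\theta_r(x)\,\frac{dr}r=a\Big\}.$$

**Corollary 8.2.** For every $d\ge3$ there is $a_c>0$ such that, almost surely, $\mathcal L_a$ is dense and path connected for all $|a|\le a_c$, and totally disconnected for all $|a|>a_c$.

*Proof.* Realise $\theta$ by applying the multiplier $c_d\,\rho^{d/2}(1+\rho^2)^{-1/2}$ to $\phi$, with the appropriate constant $c_d>0$. Put
$$\Psi(a)=\int_a^\infty z^{d/2-2}\chi_0(z)\,dz.$$
Since $|\chi_0(z)|\le C\min(1,z^{-(d-1)/2})$, we have $|\Psi'(a)|\le C\min(a^{-1/2},a^{-3/2})$. The Mellin transform of the Bessel function gives
$$\Psi(0)=2^{s-1}\frac{\Gamma(d/2)\,\Gamma(s/2)}{\Gamma((d-s)/2)}>0,\qquad s=\frac d2-1.$$
So $\chi=\Psi/\Psi(0)$ is admissible.

The integral in the definition of $\mathcal L_a$ is obtained from $\phi$ by the multiplier
$$c_d\Psi(0)\,\frac{\rho}{\sqrt{1+\rho^2}}\,\big(\chi(e^{-t}\rho)-\chi(\rho)\big).$$
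The factor $\rho/\sqrt{1+\rho^2}$ equals $1+O(\min(1,\rho^{-2}))$, so it does not affect the spectral bounds in the proof of Lemma 2.2. Hence, almost surely, $\mathcal L_{c_d\Psi(0)\alpha}=\mathcal T_\alpha$ for all $\alpha$. Apply Theorems 1 and 2. ∎
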